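\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks]{hyperref}
\calclayout
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\re}{\mathbb{R}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\sbf}{\mathbf{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\prob}{\operatorname{Pr}\nolimits}
\DeclareMathOperator{\dist}{dist}
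\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\LD}{LD}
\DeclareMathOperator{\HD}{HD}

\begin{document}

\title[The $L^p$ Dirichlet problem for the heat equation]{A geometric
characterization of the solvability of the $L^p$ Dirichlet problem for the
heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\ree$ be an open set in space-time with interior corkscrews
and parabolic Ahlfors--David regular boundary $\Sigma$. We show that $\Sigma$
is parabolic uniformly rectifiable if caloric measure is weak-$A_\infty$, or if
the $L^p$ Dirichlet estimate holds, or if bounded caloric functions satisfy
Carleson measure estimates. Unlike earlier results, this requires no thickness
of the boundary in either direction of time. We then prove that caloric measure
is non-degenerate and weak-$A_\infty$ if and only if $\Sigma$ is parabolic
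uniformly rectifiable and $\Omega$ satisfies a time-directed weak local John
condition. Non-degeneracy is automatic when $\Sigma$ is time-backward regular.
This is the analogue for the heat equation of the theorem of Azzam, Hofmann,
Martell, Mourgoglou and Tolsa.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

Let $\Omega\subset\ree$ be an open set in space-time, with boundary $\Sigma$
and parabolic surface measure $\sigma$. The purpose of this paper is to decide,
in geometric terms, when the Dirichlet problem for the heat equation in $\Omega$
can be solved with data in $L^p(d\sigma)$ for some finite $p$. Bortz, Hofmann,
Martell and Nystr\"om \cite{BHMN2} found a necessary condition: if $\Omega$ has
interior corkscrews, if $\Sigma$ is Ahlfors--David regular (ADR) both forward
and backward in time, and if caloric measure is weak-$A_\infty$, then $\Sigma$
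is parabolic uniformly rectifiable. Our first theorem removes both time-directed
hypotheses. The terms used here are defined in Section \ref{s.def}.

\begin{theorem}\label{t.UR}
Let $\Omega\subset\ree$ be an open set which satisfies the corkscrew condition
and whose boundary $\Sigma$ is ADR. Assume one of the following.
\begin{enumerate}
\item[(i)] Caloric measure is weak-$A_\infty$ with respect to $\sigma$.
\item[(ii)] The estimate $(D_p)$ holds for some $p\in(1,\infty)$.
\item[(iii)] Bounded caloric functions in $\Omega$ satisfy Carleson measure
estimates.
\end{enumerate}
Then $\Sigma$ is parabolic uniformly rectifiable, with constants depending only
on $n$ and the constants in the hypotheses.
\end{theorem}

Our second theorem identifies what must be added to uniform rectifiability to
obtain a condition that is both necessary and sufficient.

\begin{theorem}\label{t.char}
Let $\Omega\subset\ree$ be an open set which satisfies the corkscrew condition
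and whose boundary $\Sigma$ is ADR. The following are equivalent, with
quantitative dependence of the constants.
\begin{enumerate}
\item[(a)] Caloric measure is non-degenerate, and $(D_p)$ holds for some
$p\in(1,\infty)$.
\item[(b)] Caloric measure is non-degenerate and weak-$A_\infty$ with respect
to $\sigma$.
\item[(c)] $\Sigma$ is parabolic uniformly rectifiable, and $\Omega$ satisfies
the time-directed weak local John condition.
\end{enumerate}
If $\Sigma$ is time-backward ADR, then caloric measure is always
non-degenerate. In that case, and in particular under the background hypotheses
of \cite{BHMN2}, each of $(D_p)$ for some $p$ and weak-$A_\infty$ is by itself
equivalent to {\rm(c)}.
\end{theorem}

\begin{remark}
Let $\Sigma_\pm=\{(X,t):X_0=0,\ \pm t\ge0\}$ and
$\Omega_\pm=\ree\setminus\Sigma_\pm$. Neither set satisfies the time-symmetric
hypotheses of \cite{BHMN2} or of \cite{BHHW}. The set $\Omega_-$ satisfies (c),
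although its Green function does not tend to zero at the edge of $\Sigma_-$.
In $\Omega_+$ the estimate $(D_p)$ is inherited from the half-space, while
caloric measure with pole in $\{t<0\}$ vanishes. Thus non-degeneracy cannot be
omitted from (a). The corkscrew condition is needed for the rectifiability
conclusion already in the elliptic case \cite[Appendix A]{AHMMT}; it is not used
in the implications (c)$\Rightarrow$(b)$\Rightarrow$(a). As in \cite{BHMN2}, we
assume regularity at all scales, so that $\Sigma$ is unbounded.
\end{remark}

The problem originates in the study of graph domains. Kaufman and Wu \cite{KW}
showed that caloric measure may be singular on a Lip(1,1/2) graph. Lewis and
Murray \cite{LM} proved that it is an $A_\infty$ weight when the graph is
\emph{regular}, and the converse was obtained in \cite{BHMN1}. Parabolic uniform
rectifiability, introduced by Hofmann, Lewis and Nystr\"om \cite{HLN1,HLN2},
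extends the notion of a regular graph to general ADR sets. Its structure theory
is due to Bortz, Hoffman, Hofmann, Luna-Garc\'ia and Nystr\"om
\cite{BHHLN1,BHHLN2}.

The closest result to Theorem \ref{t.UR} is that of Bortz, Hidalgo-Palencia,
Hofmann and Warta \cite{BHHW}. They reach the same conclusion from (iii),
assuming in addition a capacity density condition in both directions of time.
That condition is weaker than time-symmetric ADR, and it provides the boundary
continuity of solutions and adjoint solutions used in \cite{BHMN2,BHHW}. We do
not use such continuity. Since uniform rectifiability implies (iii)
\cite{BHHLN2}, Theorem \ref{t.UR} shows that the two are equivalent under the
same hypotheses as in the elliptic theorem of Garnett, Mourgoglou and Tolsa
\cite{GMT}. A different route, through singular integrals, is studied in
\cite{HHM,MMP}.

For the Laplacian, Theorem \ref{t.char} is the theorem of Azzam, Hofmann,
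Martell, Mourgoglou and Tolsa \cite{AHMMT}, and our connectivity condition is a
time-directed form of theirs. Finding a parabolic version is listed as an open
problem in the introduction of \cite{BHHLN1}. Genschaw and Hofmann \cite{GH}
proved the equivalence of (a) and (b) for time-backward ADR boundaries.
Sufficient conditions stronger than (c), such as interior big pieces of regular
graph domains, appear in \cite{GH,BHHLN3}. To our knowledge, neither the
necessity of the connectivity condition nor the sufficiency of (c) was known.

\subsection{Outline of the proof}\

\noindent{\bf Step 1 - From the Green function to the $\beta$-numbers.}
We bound the geometric square function on any range of locations and scales
where caloric measure is comparable to $\sigma$ (Proposition \ref{p.main}). As
in \cite{LV,HLMN,BHMN2}, an integration by parts shows that the Green function
is nearly affine in most Whitney regions; in the parabolic case this computation
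comes from \cite{LN,BHMN1}. We then depart from those papers. Blow-up limits of
$\Sigma$ consist of one plane or two parallel planes. A second, vector-valued,
integration by parts shows that the latter case is rare. The $\beta$-numbers are
then estimated by summing increments of the tangent planes of the Green
function. No approximating graphs are constructed, and the theorem of
\cite{BHMN1} is not used.

\noindent{\bf Step 2 - Packing of low density cubes.}
Each hypothesis of Theorem \ref{t.UR} implies that few such ranges are needed.
The stopping time and the use of random signs are taken from \cite{GMT}, as in
\cite{BHHW}. Heat potentials of $\sigma$ supply the oscillating solutions.

\noindent{\bf Step 3 - Brownian paths give connectivity.}
With probability at least $1/2$, a Brownian path dies soon after every visit to
a Whitney region where the corona decomposition of $\Sigma$ is bad. Between such
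visits it stays on one side of a graph, and can be lifted away from $\Sigma$.
This takes the place of the argument in \cite{AHMMT} based on the
Alt--Caffarelli--Friedman formula.

\noindent{\bf Step 4 - The converse.}
We propagate lower bounds along the connecting curves, using Harnack's
inequality at bad scales and the theorem of Lewis and Murray inside each tree.
This verifies a criterion of the type introduced by Bennewitz and Lewis
\cite{BL} and adapted to caloric measure in \cite{GH}.

\subsection{Organization of the paper}
Sections \ref{s.def} and \ref{s.dyadic} contain the definitions and the known
results that we use. Section \ref{s.cal} collects elementary estimates for
caloric measure. Steps 1 to 4 occupy Sections \ref{s.main} to \ref{s.suff},
respectively.

\section{Notation and definitions}\label{s.def}

Points of $\ree=\re^n\times\re$, $n\ge1$, are written in boldface, with the same
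letter in ordinary type for the spatial component: $\X=(X,t(\X))$. For
$e\in\re^n$ we put $\X+e=(X+e,t(\X))$. Distances, diameters and Lipschitz
constants refer to the metric
\[
\|\X-\Y\|=\max\{|X-Y|,\,|t(\X)-t(\Y)|^{1/2}\},
\]
whose open balls are the cylinders $C(\X,r)$. The operators $\nabla$, $\dv$ and
$\Delta_X$ act in the spatial variables. A function is caloric if it is
annihilated by $\partial_t-\Delta_X$, and adjoint caloric if it is annihilated
by $\partial_t+\Delta_X$. The heat kernel $\Gamma$ satisfies
$\Gamma(\X)\lesssim\|\X\|^{-n}$.

We write $\Sigma=\partial\Omega\neq\emptyset$, $\delta=\dist(\cdot,\Sigma)$ and
$\Delta(\X,r)=\Sigma\cap C(\X,r)$. The measure $\sigma$ is the restriction to
$\Sigma$ of $(n+1)$-dimensional Hausdorff measure for the above metric, and $\M$
is the Hardy--Littlewood maximal operator on $(\Sigma,\sigma)$.

\begin{definition}
$\Sigma$ is \emph{ADR} if
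$M^{-1}r^{n+1}\le\sigma(\Delta(\x,r))\le Mr^{n+1}$ for all $\x\in\Sigma$ and
$r>0$. It is \emph{time-backward ADR} if the lower bound also holds for
$\Delta(\x,r)\cap\{t<t(\x)\}$. The set $\Omega$ satisfies the \emph{corkscrew
condition} if there is $c>0$ such that $\Omega\cap C(\x,r)$ contains a cylinder
of radius $cr$, for all $\x\in\Sigma$ and $r>0$.
\end{definition}

From now on $\Sigma$ is ADR. Covering by cylinders of radius $h$, we obtain
\begin{equation}\label{e.slab}
\sigma\big(\Delta(\x,r)\cap\{a\le t\le a+h^2\}\big)\lesssim r^nh,
\qquad 0<h\le r,\ a\in\re .
\end{equation}

\begin{definition}
For $\x\in\Sigma$ and $r>0$ let
\[
\beta(\x,r)^2=\inf_{\Pi}\fint_{\Delta(\x,r)}
\Big(\frac{\dist(\y,\Pi)}{r}\Big)^2d\sigma(\y),
\]
where $\Pi$ ranges over hyperplanes parallel to the time axis. Note that
$\beta\le1$. We call $\Sigma$ \emph{parabolic uniformly rectifiable} if
$\int_{\Delta(\x_0,R)}\int_0^R\beta(\x,r)^2\frac{dr}r\,d\sigma(\x)\le CR^{n+1}$
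for all $\x_0\in\Sigma$ and $R>0$.
\end{definition}

For $\X\notin\Sigma$ let $Z_s=(X+B_{2s},t(\X)-s)$, where $B$ is a standard
Brownian motion in $\re^n$. Let $\prob^\X$ be the law of $Z$, and let $\tau$ be
the first time that $Z$ hits $\Sigma$. \emph{Caloric measure} is
\[
\omega^\X(E)=\prob^\X(\tau<\infty,\ Z_\tau\in E).
\]
For $\X\in\Omega$ this agrees with the measure given by Perron's method
\cite[Part 2, Chapter IX]{Do}. For bounded Borel $f$, the function
$u_f(\X)=\int f\,d\omega^\X$ is caloric off $\Sigma$.

\begin{definition}\label{d.analytic}
(1) Caloric measure is \emph{weak-$A_\infty$} if there are $q>1$ and $C$ such
that, for $\x_0\in\Sigma$, $r>0$ and $\Y\in\Omega\setminus C(\x_0,4r)$, we have
$\omega^\Y=k^\Y\sigma$ on $\Delta(\x_0,r)$, and
\begin{equation}\label{e.RH}
\Big(\fint_{\Delta(\x,\rho)}(k^\Y)^q\,d\sigma\Big)^{1/q}
\le C\fint_{\Delta(\x,2\rho)}k^\Y\,d\sigma
\end{equation}
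whenever $\x\in\Sigma$ and $C(\x,2\rho)\subset C(\x_0,r)$. In particular
\eqref{e.RH} then holds whenever $\|\Y-\x\|\ge8\rho$.

(2) The estimate $(D_p)$ holds if
$\|N_*u_f\|_{L^p(d\sigma)}\le C\|f\|_{L^p(d\sigma)}$ for all $f\in C_c(\Sigma)$,
where $N_*u(\x)=\sup\{|u(\Y)|:\Y\in\Omega,\ \|\Y-\x\|<2\delta(\Y)\}$.

(3) Bounded caloric functions satisfy \emph{Carleson measure estimates} if
\[
\int_{\Omega\cap C(\x,r)}|\nabla h|^2\,\delta\,d\Y\le C\|h\|_\infty^2r^{n+1}
\]
for all $\x\in\Sigma$, $r>0$ and all bounded caloric $h$ in $\Omega$.

(4) Caloric measure is \emph{non-degenerate} if there are $N_0,c_0>0$ such that
$\omega^\Y(\Delta(\Y,N_0\delta(\Y)))\ge c_0$ for all $\Y\in\Omega$.
\end{definition}

\begin{definition}\label{d.john}
Let $0<\lambda\le1/2$. A \emph{$\lambda$-carrot} from $\x\in\Sigma$ to
$\PP\in\Omega$ is a curve
\[
\gamma(r)=(g(r),\,t(\x)+r^2),\qquad 0\le r\le r_0,
\]
with $\gamma(0)=\x$ and $\gamma(r_0)=\PP$, such that
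$|g(r)-g(r')|\le\lambda^{-1}|r-r'|$ and $\delta(\gamma(r))\ge\lambda r$. Let
$F_\lambda(\PP)$ be the set of $\x\in\Sigma$ for which such a curve exists. We
say that $\Omega$ satisfies the \emph{time-directed weak local John condition}
if, for some $\lambda$,
\[
\sigma(F_\lambda(\PP))\ge\lambda\,\delta(\PP)^{n+1}
\qquad\text{for all }\PP\in\Omega .
\]
\end{definition}

On a $\lambda$-carrot, $\|\gamma(r)-\x\|\le r/\lambda$ and
$\lambda\delta(\PP)\le r_0\le\delta(\PP)/\lambda$. Hence
$F_\lambda(\PP)\subset\Delta(\PP,2\lambda^{-2}\delta(\PP))$, and
$F_\lambda(\PP)$ is compact by the Arzel\`a--Ascoli theorem. If $h\ge0$ is
caloric off $\Sigma$, a chain of Harnack inequalities gives
\begin{equation}\label{e.harn}
h(\gamma(r))\le C(n,\lambda,L)\,h(\gamma(r')),\qquad 2r\le r'\le Lr .
\end{equation}

\subsection{Conventions concerning constants}
The letters $c$ and $C$, and the constants implicit in $\lesssim$ and $\approx$,
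depend only on $n$, $M$, the constants in the hypotheses of the statement being
proved, and parameters that have already been fixed in terms of these.

\section{Dyadic cubes and parabolic uniform rectifiability}\label{s.dyadic}

\subsection{Dyadic cubes}
We fix nested partitions $\dd_k$, $k\in\mathbb Z$, of $\Sigma$ as in \cite{Ch},
and put $\ell(Q)=2^{-k}$ for $Q\in\dd_k$. Cubes of different generations are
regarded as distinct. After shifting the index $k$, each cube $Q$ has a center
$\x_Q$, and
\begin{gather}
\Delta(\x_Q,c\,\ell(Q))\subset Q,\qquad \diam Q\le\ell(Q),\notag\\
\sigma\{\x\in Q:\dist(\x,\Sigma\setminus Q)\le\varrho\,\ell(Q)\}
\le C\varrho^{c}\sigma(Q),\qquad\varrho>0.\label{e.thin}
\end{gather}
A family $\mathcal X$ of cubes \emph{packs} if
$\sum_{Q\in\mathcal X,\,Q\subset R}\sigma(Q)\le C\sigma(R)$ for every cube $R$.
We use two forms of Carleson's embedding lemma. If $\mathcal X$ packs and
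$g\ge0$, then $\sum_{Q\in\mathcal X}\sigma(Q)\inf_Qg\lesssim\int g\,d\sigma$. If
$m$ is a measure on $\ree\setminus\Sigma$ with $m(C(\x,r))\lesssim r^{n+1}$ for
$\x\in\Sigma$ and $r>0$, and if $|f(\Y)|\le g(\y)$ whenever
$\y\in\Delta(\Y,2\delta(\Y))$, then $\int|f|\,dm\lesssim\int g\,d\sigma$.

\begin{lemma}\label{l.JNS}
Suppose that every cube $R$ has a subset $R'$ with $\sigma(R')\ge\sigma(R)/2$
and $\int_{R'}\int_0^{\ell(R)}\beta^2\frac{dr}r\,d\sigma\le C\sigma(R)$. Then
$\Sigma$ is parabolic uniformly rectifiable.
\end{lemma}

\begin{proof}
Let $\alpha(Q)=\sup\{\beta(\x,r)^2:\x\in Q,\ \ell(Q)/2<r\le\ell(Q)\}$. Then
$\alpha(Q)\lesssim\int_{2\ell(Q)}^{4\ell(Q)}\beta(\y,r)^2\frac{dr}r$ for every
$\y\in Q$. By Chebyshev's inequality, $\sum_{Q\subset R}\alpha(Q)1_Q\le C$ on a
quarter of $R$. The John--Nirenberg--Str\"omberg lemma
\cite[Lemma IV.1.12]{DS}, whose proof uses only the nesting of the cubes, gives
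$\sum_{Q\subset R}\alpha(Q)\sigma(Q)\lesssim\sigma(R)$ for all $R$.
\end{proof}

We also recall Whitney's construction. If $d$ is a positive $1$-Lipschitz
function on $\ree$, or on $\re^{n-1}\times\re$, there is a smooth partition of
unity $\{\zeta_i\}$, subordinate to cylinders $C(\Y_i,d(\Y_i)/100)$ of bounded
overlap, with
\begin{equation}\label{e.whit}
d|\nabla\zeta_i|+d^2|\nabla^2\zeta_i|+d^2|\partial_t\zeta_i|\lesssim1 .
\end{equation}

\subsection{Regular Lip(1,1/2) graphs}
Given orthonormal spatial coordinates, we write $\Y=(Y_0,\pi\Y)$ with
$\pi\Y\in\re^{n-1}\times\re$, and let $e_0$ be the first coordinate vector.
Cylinders in $\re^{n-1}\times\re$ are denoted by $C'(\z,r)$. A Lipschitz
function $\psi$ on $\re^{n-1}\times\re$ is \emph{regular} if
$D_t^{1/2}\psi$ belongs to parabolic BMO. Equivalently, and with control of the
constants, $\beta_\psi(\z,r)^2\,d\z\,dr/r$ is a Carleson measure, where
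$\beta_\psi(\z,r)^2=\inf_Lr^{-2}\fint_{C'(\z,r)}|\psi-L|^2$ and $L$ ranges over
affine functions of the spatial variables; see \cite[Section 2]{HLN2} and the
introduction of \cite{BHHLN1}.

\begin{lemma}\label{l.reg}
If $D$ is a positive $1$-Lipschitz function on $\re^{n-1}\times\re$, there is a
regular Lipschitz function $\widetilde D$, with constants depending only on $n$,
such that $D/2\le\widetilde D\le2D$.
\end{lemma}

\begin{proof}
Put $\widetilde D=\sum_iD(\Y_i)\zeta_i$. By \eqref{e.whit},
$|\nabla\widetilde D|+D|\nabla^2\widetilde D|+D|\partial_t\widetilde D|
\lesssim1$. So $\widetilde D$ is Lipschitz, and
$\beta_{\widetilde D}(\z,r)\lesssim r/D(\z)$ for $r\le D(\z)/2$. For larger $r$
take $L=0$, which gives
$\beta_{\widetilde D}(\z,r)^2\lesssim\fint_{C'(\z,r)}(D/r)^21_{\{D\le3r\}}$.
The Carleson condition follows from Fubini's theorem.
\end{proof}

Lewis and Murray proved that caloric measure for the region above a regular
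graph is an $A_\infty$ weight. Together with Harnack's inequality, this gives
the following statement.

\begin{theorem}[\cite{LM}]\label{t.LM}
Let $\varphi$ be a regular Lipschitz function and
$\mathcal D=\{\Y:Y_0>\varphi(\pi\Y)\}$. Let $\rho,\theta>0$, and let $\A$
satisfy $A_0\ge\varphi(\pi\A)+\rho$. If
$G\subset\partial\mathcal D\cap C(\A,40\rho)\cap\{t\le t(\A)-\rho^2\}$ is a
Borel set with $|\pi G|\ge\theta\rho^{n+1}$, then
$\omega^\A_{\mathcal D}(G)\ge c$, where $c>0$ depends only on $n$, $\theta$ and
the constants of $\varphi$.
\end{theorem}

\subsection{The bilateral corona decomposition}
A \emph{tree} is a family $\sbf$ of cubes with a top element $Q(\sbf)$
containing all the others, such that $Q\in\sbf$ and $Q\subset Q'\subset Q(\sbf)$
imply $Q'\in\sbf$.

\begin{theorem}[{\cite[Theorem 3.2]{BHHLN1}}]\label{t.corona}
Let $\Sigma$ be parabolic uniformly rectifiable and $0<\eta<1$. The dyadic cubes
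can be partitioned into trees and a family of \emph{bad} cubes, so that the bad
cubes and the tops of the trees pack. For each tree $\sbf$ there are spatial
coordinates and a regular function $\psi$, with Lipschitz constant at most
$\eta$, such that $H(\Y)=Y_0-\psi(\pi\Y)$ satisfies
\begin{equation}\label{e.corona}
\big|\delta(\Y)-|H(\Y)|\big|\le\eta\,\ell(Q)
\qquad\text{if }Q\in\sbf\text{ and }\dist(\Y,Q)\le\ell(Q)/\eta .
\end{equation}
All constants depend only on $n$, $\eta$ and the uniform rectifiability
constants.
\end{theorem}

In \cite{BHHLN1} the conclusion is that, for any given $\eps$ and $\kappa$, the
graph has Lipschitz constant $O(\eps)$, and it and $\Sigma$ lie within
$\eps\diam Q$ of each other in the $\kappa$-fold dilate of $Q$. The choice
$\eps=c\eta^2$, $\kappa=C/\eta$ gives \eqref{e.corona}.

\section{Estimates for caloric measure}\label{s.cal}

\begin{lemma}\label{l.pot}
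For $\y\in\Sigma$ and a Borel set $E\subset\Delta(\y,r)$, let
$\phi_E(\Y)=\int_E\Gamma(\Y-\z)\,d\sigma(\z)$. Then
\begin{equation}\label{e.pot}
\phi_E(\Y)\lesssim\min\{r,\ r^{n+1}\|\Y-\y\|^{-n}\},\qquad
\phi_E(\Y)=\int\phi_E\,d\omega^\Y\quad(\Y\notin\Sigma).
\end{equation}
Moreover, for each $A\ge1$ there are $N,c>0$ such that
\begin{equation}\label{e.hit}
\omega^\Y(\Delta(\y,Nr))\ge c\qquad\text{if }\Y\notin\Sigma,\quad
\|\Y-\y\|\le Ar,\quad t(\Y)-t(\y)\ge r^2 .
\end{equation}
If $\Sigma$ is time-backward ADR, then caloric measure is non-degenerate.
\end{lemma}

\begin{proof}
By ADR, $\int_{\Delta(\Y,\rho)}\|\Y-\z\|^{-n}d\sigma(\z)\lesssim\rho$ for all
$\Y$ and $\rho$. This gives the bound in \eqref{e.pot} and shows that $\phi_E$
is continuous on $\ree$. Since $\phi_E$ is also caloric off $\Sigma$ and
vanishes for $t\le t(\y)-r^2$, the identity follows by optional stopping.

For \eqref{e.hit}, take $E=\Delta(\y,r/2)$. Then
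$c(A)r\le\phi_E(\Y)\le Cr\,\omega^\Y(\Delta(\y,Nr))+CN^{-n}r$, and we choose $N$
large. Finally, let $\Sigma$ be time-backward ADR and let $\x\in\Sigma$ be
nearest to $\Y$. By \eqref{e.slab} there is $\y\in\Delta(\x,C\delta(\Y))$ with
$t(\y)\le t(\x)-4\delta(\Y)^2$. Apply \eqref{e.hit} with $r=\delta(\Y)$.
\end{proof}

\begin{lemma}\label{l.K}
If caloric measure is weak-$A_\infty$, or if $(D_p)$ holds for some
$p\in(1,\infty)$, then there is $q>1$ such that, for all $\Y\in\Omega$ and
$N\ge1$, we have $\omega^\Y=k^\Y\sigma$ and
\begin{equation}\label{e.K}
\int_{\Delta(\Y,N\delta(\Y))}(k^\Y)^q\,d\sigma
\le C_N\,\delta(\Y)^{(n+1)(1-q)} .
\end{equation}
\end{lemma}

\begin{proof}
In the first case, cover by surface balls of radius $\delta(\Y)/8$ and use
\eqref{e.RH}. In the second, $|u_f(\Y)|\le N_*u_f$ on $\Delta(\Y,2\delta(\Y))$,
so $|u_f(\Y)|\lesssim\delta(\Y)^{-(n+1)/p}\|f\|_p$. Duality gives \eqref{e.K}
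with $q=p'$.
\end{proof}

\begin{lemma}\label{l.escape}
If caloric measure is non-degenerate, there is $\alpha>0$ such that
\[
\prob^\Y\big(\diam Z[0,\tau)>A\,\delta(\Y)\big)\le CA^{-\alpha},
\qquad \Y\in\Omega,\ A\ge1 .
\]
In particular $\tau<\infty$ almost surely, and $u_f$ attains the boundary values
$f\in C_c(\Sigma)$ continuously.
\end{lemma}

\begin{proof}
With probability at least $c_0$ we have $\tau\le N_0^2\delta(\Y)^2$. Choose
$N_1$ so large that $Z$ leaves $C(\Y,N_1\delta(\Y))$ within that time with
probability at most $c_0/2$. Then $Z$ leaves this cylinder before time $\tau$
with probability at most $1-c_0/2$, and at the exit point
$\delta\le(N_1+1)\delta(\Y)$. By the strong Markov property, $Z$ leaves
$C(\Y,(N_1+1)^j\delta(\Y))$ before time $\tau$ with probability at most
$(1-c_0/2)^j$.
\end{proof}

\begin{proof}[Proof of {\rm(b)}$\Rightarrow${\rm(a)} in Theorem \ref{t.char}]
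Let $\Y\in\Omega$, $\x\in\Delta(\Y,2\delta(\Y))$ and $r_j=2^j\delta(\Y)$,
$j\ge0$. Cover $A_j=\Delta(\Y,r_{j+1})\setminus\Delta(\Y,r_j)$ by boundedly many
surface balls of radius $r_j/8$ centered in $A_j$. By H\"older's inequality and
\eqref{e.RH},
\[
\int_{A_j}|f|\,d\omega^\Y\lesssim\big(\M|f|^{q'}(\x)\big)^{1/q'}\,
\omega^\Y\big(\Sigma\setminus\Delta(\Y,r_j/2)\big).
\]
The last factor is $O(2^{-j\alpha})$ by Lemma \ref{l.escape}. Hence
$N_*u_f\lesssim(\M|f|^{q'})^{1/q'}$, and $(D_p)$ holds for $p>q'$.
\end{proof}

\section{The Green function and the geometric square function}\label{s.main}

In this section $\Sigma$ may be any closed ADR set.

\begin{proposition}\label{p.main}
Let $R>0$, $\Lambda\ge1$ and $\delta(\PP)\ge4R$. Let $d$ be a $1$-Lipschitz
function on $\ree$ with $\inf d>0$. Suppose that
\begin{equation}\label{e.dens}
\Lambda^{-1}(r/R)^{n+1}\le\omega^\PP(\Delta(\x,r))\le\Lambda(r/R)^{n+1}
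\qquad\text{if }\x\in\Sigma,\ 2d(\x)\le r\le R .
\end{equation}
Then for every $\x_0\in\Sigma$,
\[
\int_{\Delta(\x_0,R)}\int_{d(\x)}^R\beta(\x,r)^2\,\frac{dr}r\,d\sigma(\x)
\le C(n,M,\Lambda)\,R^{n+1}.
\]
\end{proposition}

Here and below, integrals $\int_a^b$ with $a>b$ are zero. We rescale so that
$R=1$, and put
\[
\mu=\omega^\PP,\qquad
u(\Y)=\Gamma(\PP-\Y)-\int\Gamma(\z-\Y)\,d\mu(\z).
\]
By the strong Markov property, $u$ is the occupation density of $Z$ up to time
$\tau$. Thus $0\le u\lesssim1$ in $\{0<\delta<3\}$, and
$(\partial_t+\Delta_X)u=\mu$ in $\{\delta<3\}$ in the sense of distributions.
By \eqref{e.pot}, $\int_Eu\,d\sigma=\phi_E(\PP)-\int\phi_E\,d\mu=0$ for every
bounded Borel set $E\subset\Sigma$. Hence
\begin{equation}\label{e.zero}
u=0\quad\sigma\text{-almost everywhere on }\Sigma .
\end{equation}
This is the only boundary information about $u$ that we need.

\subsection{Linear growth}

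\begin{lemma}\label{l.growth}
In $\{0<\delta\le2\}$ we have $|\nabla^ju|\lesssim(\delta+d)\,\delta^{-j}$ for
$0\le j\le3$.
\end{lemma}

\begin{proof}
By interior estimates it suffices to show that $u\lesssim\delta+d$ in
$\{0<\delta<3\}$. Fix $\x\in\Sigma$ and let $\bar u(r)=\fint_{C(\x,r)}u$. For
$2d(\x)\le r\le1$ put
\[
w(\Y)=\int_{\Delta(\x,r)}\Gamma(\z-\Y)\,d\mu(\z),\qquad v=u+w .
\]
Then $v$ is adjoint caloric and non-negative in $C(\x,r)$. By Fubini's theorem
and \eqref{e.dens}, $\fint_{C(\x,r)}w\lesssim r$. Therefore
\begin{equation}\label{e.v}
\sup_{C(\x,r/2)}\big(v+r^2|\nabla^2v|+r^2|\partial_tv|\big)
\lesssim\fint_{C(\x,r)}v\lesssim\bar u(r)+r .
\end{equation}
Let $0<\theta\le1/6$. By \eqref{e.zero}, Fubini's theorem and ADR,
\[
\fint_{\Delta(\x,\theta r)}v\,d\sigma=\fint_{\Delta(\x,\theta r)}w\,d\sigma
\lesssim\theta^{-n}r .
\]
So $v(\x')\lesssim\theta^{-n}r$ for some $\x'\in\Delta(\x,\theta r)$. Expand $v$
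at $\x'$ and average over $C(\x',2\theta r)\supset C(\x,\theta r)$. The term
linear in space has mean zero, so \eqref{e.v} gives
\[
\bar u(\theta r)\lesssim\fint_{C(\x',2\theta r)}v
\lesssim\theta^2\bar u(r)+\theta^{-n}r .
\]
Fix $\theta$ small. Then
$\bar u(\theta r)/(\theta r)\le\frac12\bar u(r)/r+C$. Since
$\bar u(1)\lesssim1$, iteration gives $\bar u(r)\lesssim r$ for
$2d(\x)\le r\le1$. By \eqref{e.v}, $u\le v\lesssim r$ in $C(\x,r/2)$ for such
$r$. Given $\Y$, apply this with $\x$ nearest to $\Y$ and
$r=4(\delta(\Y)+d(\Y))$. If this $r$ exceeds $1$, use $u\lesssim1$ instead.
\end{proof}

\subsection{Two integrations by parts}
With $\zeta_i$ as in \eqref{e.whit}, let $\Psi$ be the sum of those $\zeta_i$
for which $\delta(\Y_i)\ge d(\Y_i)/20$. Then $\Psi=1$ where $\delta\ge d/10$,
and $\Psi=0$ where $\delta\le d/30$. In particular $\Psi$ vanishes near
$\Sigma$, and
\[
|\nabla\Psi|+\delta|\partial_t\Psi|\lesssim\delta^{-1}1_{\mathcal E},
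\qquad\mathcal E=\{d/30\le\delta\le d/10\}.
\]
If $\Y\in\mathcal E$, then $d\approx\delta(\Y)$ on $\Delta(\Y,2\delta(\Y))$, a
set of measure comparable to $\delta(\Y)^{n+1}$. By Fubini's theorem, for
$\x\in\Sigma$ and $r>0$,
\begin{equation}\label{e.layer}
\int_{\mathcal E\cap C(\x,r)}\frac{d\Y}{\delta(\Y)}
\lesssim\int_{\Delta(\x,3r)}\frac{|C(\y,d(\y))|}{d(\y)^{n+2}}\,d\sigma(\y)
\lesssim r^{n+1}.
\end{equation}

Let $\Theta$ be a homogeneous polynomial of degree $k\ge2$ on $\re^n$. Write
$f=\Theta(\nabla u)$, and let $\Theta_i,\Theta_{ij}$ be the derivatives of
$\Theta$ evaluated at $\nabla u$. Off $\Sigma$ we have $u_t=-\Delta_Xu$ and
$(\partial_t+\Delta_X)f=\sum\Theta_{ij}\nabla u_i\cdot\nabla u_j$. Also
$\sum u_i\Theta_i=kf$. Therefore
\begin{align*}
\dv(f\nabla u-u\nabla f)
&=\partial_t(uf)-2fu_t-u\sum\Theta_{ij}\nabla u_i\cdot\nabla u_j,\\
\sum\partial_i(uu_t\Theta_i)
&=\partial_t(uf)+(k-1)fu_t+uu_t\sum\Theta_{ij}u_{ij}.
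\end{align*}
Eliminating $fu_t$, we obtain
\begin{equation}\label{e.law}
\partial_tW-\dv V=u\sum\Theta_{ij}
\Big(\nabla u_i\cdot\nabla u_j-\frac2{k-1}u_tu_{ij}\Big),
\end{equation}
where
\[
V=f\nabla u-u\nabla f+\frac2{k-1}\,uu_t\,(\Theta_i)_i,\qquad
W=\frac{k+1}{k-1}\,uf .
\]
By Lemma \ref{l.growth}, $|\nabla u|+|V|+|W|/\delta\lesssim1$ on
$\{\delta\le2\}\cap\operatorname{supp}\Psi$. Define
\[
dm=1_{\{\delta<1/2\}}\big(\Psi u|\nabla^2u|^2+\delta^{-1}1_{\mathcal E}\big)\,d\Y .
\]

First take $\Theta(p)=|p|^2$. The right side of \eqref{e.law} is then
$2u|\nabla^2u|^2+4uu_t^2$. Multiply by $\Psi$ times a standard cutoff for
$C(\x,r)$ supported in $C(\x,2r)$, integrate by parts, and use \eqref{e.layer}.
This gives
\begin{equation}\label{e.carl}
m(C(\x,r))\lesssim r^{n+1},\qquad\x\in\Sigma,
\end{equation}
for $r\le1$, and then for all $r$ by covering.

Next take $\Theta(p)=|p|^2p_l$, $1\le l\le n$, and denote the corresponding
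fields by $V^l,W^l$. For $\phi\in C_c^\infty(\{\delta<1/2\};\re^n)$ put
\[
T(\phi)=\sum_l\int\Psi\,\big(W^l\partial_t\phi_l-V^l\cdot\nabla\phi_l\big)\,d\Y .
\]
On the support of $\Psi\phi$, the right side of \eqref{e.law} is
$O(u|\nabla^2u|^2)$. Integrating by parts, we find that
\begin{equation}\label{e.T}
|T(\phi)|\lesssim\int|\phi|\,dm .
\end{equation}

\subsection{One plane or two}
Let $K\ge100$. For $\x\in\Sigma$ and $r>0$ set
\[
a(\x,r)^2=r^{-n-1}\,m\big(C(\x,Kr)\cap\{\delta>r/K\}\big).
\]
We say that the pair $(\x,r)$ is
\begin{itemize}
\item \emph{quiet} if $Kr\le1/2$, $a(\x,r)\le1/K$, and $d\le r/K$ on
$\Delta(\x,Kr)$;
\item \emph{flat} if there is a unit vector $e$ with
$|\nabla u(\x+re)|\ge2/K$ and
\[
\big|\delta(\Y)-|(Y-x)\cdot e|\big|\le r/100\qquad\text{for all }\Y\in C(\x,2r);
\]
\item \emph{split} if it is quiet and there is
$\phi\in C_c^\infty(C(\x,20r);\re^n)$ with
\[
\int\phi\,d\sigma=0,\qquad|\phi|+r|\nabla\phi|+r^2|\partial_t\phi|\le1,\qquad
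T(\phi)\ge r^{n+1}/K .
\]
\end{itemize}
If $(\x,r)$ is quiet, then $d\le\delta+r/K$ in $C(\x,Kr/2)$. In particular
$\Psi=1$ at the points of that cylinder where $\delta\ge r/K$.

\begin{lemma}\label{l.blow}
There is $K=K(n,M,\Lambda)\ge100$ such that every quiet pair is flat or split.
\end{lemma}

\begin{proof}
Suppose not. Then for every large integer $j$ there are data as in Proposition
\ref{p.main} and a pair $(\x_j,r_j)$ which, for $K=j$, is quiet but neither flat
nor split. Translate and dilate parabolically so that this pair becomes $(0,1)$,
dividing $u$ by $r_j$ and $\mu$, $\sigma$ by $r_j^{n+1}$. Denote the rescaled
objects by a subscript $j$.

Along a subsequence, $\delta_j\to\delta_\infty=\dist(\cdot,\Sigma_\infty)$
locally uniformly, where $\Sigma_\infty\ni0$ is closed. By ADR,
$\Sigma_\infty$ has Lebesgue measure zero. By Lemma \ref{l.growth},
$0\le u_j\lesssim\delta_j+1/j$ a.e.\ in $C(0,j/2)$. So we may assume that
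$u_j\to u_\infty$ smoothly on compact subsets of
$\ree\setminus\Sigma_\infty$, and in $L^1_{\rm loc}(\ree)$. We have
$0\le u_\infty\lesssim\delta_\infty$, so $u_\infty$ extends continuously by zero
to $\Sigma_\infty$. The measures $\mu_j$ converge weakly to
$\mu_\infty=(\partial_t+\Delta_X)u_\infty$. By \eqref{e.dens}, the support of
$\mu_\infty$ is exactly $\Sigma_\infty$.

Since $a_j(0,1)\to0$, we have $u_\infty|\nabla^2u_\infty|^2=0$ off
$\Sigma_\infty$. Thus on each component $O$ of $\{u_\infty>0\}$, both
$\nabla^2u_\infty$ and $\partial_tu_\infty$ vanish, and $u_\infty$ coincides with
an affine function $L$ of the spatial variables. This function vanishes on
$\partial O\ne\emptyset$. Hence $O$ is open and closed in the half-space
$\{L>0\}$, and equals it. There are at most two disjoint half-spaces, and they
have opposite normals. Since $\mu_\infty$ is a positive multiple of Lebesgue
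measure on the boundary of each, we conclude that for some unit vector $e$ and
some $h\ge0$,
\[
\Sigma_\infty=\{Y\cdot e=0\}\cup\{Y\cdot e=-h\},\qquad
u_\infty=\kappa_+(Y\cdot e)_++\kappa_-(-Y\cdot e-h)_+ .
\]
Here $\kappa_+>0$ and $\kappa_-\ge0$, and $\kappa_->0$ if $h>0$.

If $h\le1/200$ or $h\ge10$, the pair $(0,1)$ is flat for large $j$, a
contradiction. So $1/200<h<10$. Fix $0\le\zeta^+\in C_c^\infty(C(0,1/400))$ with
$\zeta^+(0)>0$, and let $\zeta^-=\zeta^+(\cdot+he)$. The support of each
function meets only one of the two planes. The fields $\Psi_jV^l_j$ and
$\Psi_jW^l_j$ are locally uniformly bounded and converge almost everywhere. In
the limit, $W^l$ does not depend on $t$, and
$V^l=|\nabla u_\infty|^2(\partial_lu_\infty)\nabla u_\infty$. Hence
\[
T_j(e\,\zeta^\pm)\longrightarrow\pm\kappa_\pm^4\,I,
\]
where $I>0$ is the integral of $\zeta^+$ over $\{Y\cdot e=0\}$. By ADR,
$s_j^\pm=\int\zeta^\pm d\sigma_j\approx1$ for large $j$. The function
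$\phi_j=e\,(\zeta^+/s_j^+-\zeta^-/s_j^-)$ has $\int\phi_j\,d\sigma_j=0$, its
derivatives are bounded independently of $j$, and $\liminf T_j(\phi_j)>0$. A
fixed multiple of $\phi_j$ shows that $(0,1)$ is split for large $j$, again a
contradiction.
\end{proof}

We fix this $K$, and we fix $\x_0\in\Sigma$.

\subsection{Packing of the split pairs}

\begin{lemma}\label{l.split}
The split pairs in $\Delta(\x_0,2)\times(0,1]$ are contained in a Borel set
$\mathcal S$ with $\iint_{\mathcal S}\frac{dr}r\,d\sigma\lesssim1$.
\end{lemma}

\begin{proof}
For $k\ge0$, consider the points $\x\in\Delta(\x_0,2)$ such that $(\x,r)$ is
split for some $r\in(2^{-k-1},2^{-k}]$. Let $I_k$ be a maximal
$2^{-k}$-separated subset of them, and let $\phi_{k,\x}$, $\x\in I_k$, be
corresponding test functions. Put
\[
\Xi_k=2^{-k(n+1)}\#I_k,\qquad\Xi=\sum_k\Xi_k,\qquad
f_k=\sum_{\x\in I_k}\phi_{k,\x},\qquad f=\sum_kf_k .
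\]
These sums are finite because $\inf d>0$. Take for $\mathcal S$ the union of the
sets $\Delta(\x,2^{-k})\times(2^{-k-1},2^{-k}]$, $\x\in I_k$. It suffices to
show that $\Xi\lesssim1$.

Each $f_k$ is bounded by $C$ and has Lipschitz constant at most $C2^k$. Since
$\int\phi_{k,\x}\,d\sigma=0$, we have
$|\int f_i\cdot f_k\,d\sigma|\lesssim2^{i-k}\,\Xi_k$ for $i\le k$. Therefore
$\|f\|_{L^2(d\sigma)}^2\lesssim\Xi$.

Let $\Y\notin\Sigma$ and $\rho=\delta(\Y)$. Choose $g\ge0$ supported in
$C(\Y,3\rho)$, with $\int g\,d\sigma=1$, $g\lesssim\rho^{-n-1}$, and Lipschitz
constant at most $C\rho^{-n-2}$. If $20\cdot2^{-k}\ge\rho$, then
$|f_k(\Y)-\int gf_k\,d\sigma|\lesssim2^k\rho$. Otherwise $f_k(\Y)=0$, and
$|\int gf_k\,d\sigma|\lesssim2^{-k}/\rho$ by cancellation. Summing in $k$ gives
\[
|f(\Y)|\lesssim1+\M f(\y)\qquad\text{for all }\y\in\Delta(\Y,2\rho).
\]
The function $f$ is supported in $C(\x_0,3)\cap\{\delta<1/2\}$. By \eqref{e.T},
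\eqref{e.carl} and Carleson's embedding lemma,
\[
\Xi\lesssim T(f)\lesssim\int|f|\,dm
\lesssim\int_{\Delta(\x_0,4)}(1+\M f)\,d\sigma\lesssim1+\Xi^{1/2}.
\]
Hence $\Xi\lesssim1$.
\end{proof}

Call $(\x,r)\in\Delta(\x_0,2)\times(0,1]$ \emph{good} if it is quiet and does not
belong to $\mathcal S$. Good pairs are flat, by Lemma \ref{l.blow}. Set
$\alpha=a$ on good pairs and $\alpha=1$ on all others. We claim that
\begin{equation}\label{e.alpha}
\int_{\Delta(\x_0,2)}\int_{d(\x)}^1\alpha(\x,r)^2\,\frac{dr}r\,d\sigma(\x)
\lesssim1 .
\end{equation}
By \eqref{e.carl} and Fubini's theorem, \eqref{e.alpha} holds with $a$ in place
of $\alpha$. This also controls the pairs with $a>1/K$. The pairs with
$Kr>1/2$ contribute $O(1)$, and so do those in $\mathcal S$. Finally, suppose
that $d(\x)\le r$ and that $d(\y)>r/K$ for some $\y\in\Delta(\x,Kr)$. Then
$r/(2K)<d<2Kr$ on $\Delta(\y,r/(2K))$, so
\[
1\lesssim r^{-n-1}\,\sigma\{\z\in\Delta(\x,2Kr):\ r/(2K)<d(\z)<2Kr\}.
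\]
By Fubini's theorem these pairs also contribute $O(1)$. This proves
\eqref{e.alpha}.

\subsection{Proof of Proposition \ref{p.main}}
Fix a smooth $\chi:\re^n\to[0,1]$ with $\chi(p)=0$ for $|p|\le1/K$ and
$\chi(p)=1$ for $|p|\ge2/K$. For $\y\in\Delta(\x_0,2)$ define
\begin{gather*}
g_\y(\Y)=\chi(\nabla u(\Y))\,\big[u(\Y)+\nabla u(\Y)\cdot(y-Y)\big],\\
b(\y,r)=\sup\{|g_\y(\Y)|:\ \Y\in C(\y,r),\ \delta(\Y)>r/10\},
\end{gather*}
with $\sup\emptyset=0$. We claim that
\begin{equation}\label{e.rec}
b(\y,r)\le
\begin{cases}
Cr&\text{if }d(\y)\le r\le1,\\
b(\y,r/2)+Cr\,a(\y,r)&\text{if }(\y,r)\text{ is good}.
\end{cases}
\end{equation}
The first bound is immediate from Lemma \ref{l.growth}.

Let $(\y,r)$ be good, and let $\Y\in C(\y,r)$ with $\delta(\Y)\ge r/20$. We
first show that
\begin{equation}\label{e.dg}
|\nabla g_\y(\Y)|+r|\partial_tg_\y(\Y)|\lesssim a(\y,r).
\end{equation}
We may assume that $|\nabla u(\Y)|\ge1/K$, since otherwise $g_\y$ vanishes near
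$\Y$. By Lemma \ref{l.growth}, $\nabla u$ differs from $\nabla u(\Y)$ by at most
$1/(2K)$ in $C(\Y,2cr)$, for a small $c>0$. Moving a distance $cr$ in the
direction of $-\nabla u(\Y)$, and using $u\ge0$, we see that $u\gtrsim r$ in
$C(\Y,cr)$. Also $\Psi=1$ there. Hence
$\int_{C(\Y,cr)}|\nabla^2u|^2\lesssim r^na(\y,r)^2$, and interior estimates give
\[
r|\nabla^2u(\Y)|+r^2|\nabla^3u(\Y)|\lesssim a(\y,r).
\]
The bracket in the definition of $g_\y$ is $O(r)$. Its gradient is
$\nabla^2u\,(y-Y)$ and its time derivative is $u_t+\nabla u_t\cdot(y-Y)$. Since
$u_t=-\Delta_Xu$, \eqref{e.dg} follows.

Now let $\Y\in C(\y,r)$ with $\delta(\Y)>r/10$, and let $e$ be given by
flatness. Then $\pm(Y-y)\cdot e\ge9r/100$ for one choice of sign. With the same
sign, put $\Y'=\y\pm re/4$. The segment from $\Y$ to $\Y'$ lies in $C(\y,r)$,
and $\delta>r/20$ on it. So
$|g_\y(\Y)|\le|g_\y(\Y')|+Cr\,a(\y,r)$ by \eqref{e.dg}, while
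$|g_\y(\Y')|\le b(\y,r/2)$. This proves \eqref{e.rec}.

For $d(\y)\le r\le1$, iterate \eqref{e.rec} until a pair that is not good is
reached. This happens at a scale at least $d(\y)$, because good pairs $(\y,s)$
satisfy $d(\y)\le s/K$. Thus
\[
\frac{b(\y,r)}r\lesssim\sum_{j\ge0:\ 2^{-j}r\ge d(\y)}2^{-j}\alpha(\y,2^{-j}r).
\]
By Minkowski's inequality and \eqref{e.alpha},
\begin{equation}\label{e.b}
\int_{\Delta(\x_0,2)}\int_{d(\y)}^1\Big(\frac{b(\y,r)}r\Big)^2
\frac{dr}r\,d\sigma(\y)\lesssim1 .
\end{equation}

Finally, let $(\x,r)$ be good with $\x\in\Delta(\x_0,1)$, and let $\Y=\x+re$ be
the point given by flatness, so that $|\nabla u(\Y)|\ge2/K$. Let $\Pi$ be the
hyperplane $\{\z:u(\Y)+\nabla u(\Y)\cdot(z-Y)=0\}$. For $\y\in\Delta(\x,r)$ we
have $\Y\in C(\y,2r)$ and $\delta(\Y)>r/5$. Hence
$\dist(\y,\Pi)\le K|g_\y(\Y)|\le Kb(\y,2r)$, and
\[
\beta(\x,r)^2\lesssim\fint_{\Delta(\x,r)}\Big(\frac{b(\y,2r)}{2r}\Big)^2
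1_{\{d(\y)\le2r\le1\}}\,d\sigma(\y).
\]
For pairs that are not good, $\beta\le1=\alpha$. The proposition now follows
from Fubini's theorem, \eqref{e.b} and \eqref{e.alpha}. \qed

\section{Proof of Theorem \ref{t.UR}}\label{s.UR}

\subsection{Poles and low density cubes}
Let $Q$ be a cube and $\rho=\kappa\,\ell(Q)$, where $\kappa$ is small. Until
$\kappa$ and $\Lambda$ are fixed below, constants do not depend on them. By
\eqref{e.slab} there are $\y,\z\in\Delta(\x_Q,\rho)$ with
$t(\z)-t(\y)\ge3c_1^2\rho^2$. By the corkscrew condition there is a point
$\PP_Q$ with
\[
C(\PP_Q,4c_2\rho)\subset\Omega\cap C(\z,c_1\rho).
\]
Let $\phi_Q=\rho^{-1}\phi_E$ with $E=\Delta(\y,c_2\rho/2)$, in the notation of
Lemma \ref{l.pot}. The cylinder $C(\PP_Q,4c_2\rho)$ lies at least $c_1^2\rho^2$
later than $E$. Therefore
\[
0\le\phi_Q\lesssim1,\qquad\phi_Q\lesssim\kappa^n\text{ on }\Sigma\setminus Q,
\qquad\phi_Q(\PP_Q)\gtrsim1 .
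\]
Choose a unit vector $e$ with $(P_Q-y)\cdot e\ge0$, and put
$\Y_Q=\PP_Q+(c_2\rho e,-c_2^2\rho^2)$. Then $(Y_Q-x)\cdot e\ge c_2\rho/2$ for
all $\x\in E$. Differentiating the heat kernel in the direction $e$ gives
$|\nabla\phi_Q(\Y_Q)|\gtrsim1/\rho$.

For large $\Lambda$, let $\LD(Q)$ be the family of maximal proper subcubes $Q'$
of $Q$ such that $\omega^{\PP_Q}(Q')<\Lambda^{-1}\sigma(Q')/\sigma(Q)$. Put
\[
E_Q=Q\setminus\bigcup_{Q'\in\LD(Q)}Q',\qquad
h_Q(\Y)=\int_{E_Q}\phi_Q\,d\omega^\Y .
\]
By \eqref{e.pot}, the caloric function $\phi_Q-h_Q$ equals
$\int_{\Sigma\setminus E_Q}\phi_Q\,d\omega^\Y\ge0$. Its value at $\PP_Q$ is
$O(\kappa^n+\Lambda^{-1})$. By Harnack's inequality and interior estimates, its
gradient at $\Y_Q$ is $O((\kappa^n+\Lambda^{-1})/\rho)$. We fix $\kappa$ small
and $\Lambda$ large, so that $h_Q(\PP_Q)\gtrsim1$ and
$|\nabla h_Q(\Y_Q)|\gtrsim1/\rho$. It follows that
\begin{equation}\label{e.osc}
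\omega^{\PP_Q}(E_Q)\gtrsim1,\qquad
\int_{C(\Y_Q,c_2\rho)}|\nabla h_Q|^2\,\delta\,d\Y\gtrsim\sigma(Q).
\end{equation}
Note that $\delta(\PP_Q)\approx\ell(Q)$ and $\delta(\PP_Q)\le\ell(Q)$.

Fix a cube $R$. Let $\mathcal L$ be the smallest family that contains $R$, and
contains $\LD(Q)$ whenever it contains $Q$. The sets $E_Q$, $Q\in\mathcal L$,
are pairwise disjoint.

\begin{lemma}\label{l.LD}
Under any of {\rm(i)}, {\rm(ii)}, {\rm(iii)} we have
$\sum_{Q\in\mathcal L}\sigma(Q)\lesssim\sigma(R)$.
\end{lemma}

\begin{proof}
Under (i) or (ii), H\"older's inequality, \eqref{e.K} and \eqref{e.osc} give
$\sigma(E_Q)\gtrsim\sigma(Q)$, and the claim follows from disjointness. Under
(iii), let $h=\sum\pm h_Q$, where $Q$ runs over a finite subfamily of
$\mathcal L$. Then $|h|\lesssim1$ by disjointness. Apply (iii) to $h$ in
$C(\x_R,2\ell(R))$ and average over all choices of signs. We get
\[
\sum_Q\int_{\Omega\cap C(\x_R,2\ell(R))}|\nabla h_Q|^2\,\delta\,d\Y
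\lesssim\sigma(R),
\]
and \eqref{e.osc} gives the claim.
\end{proof}

\subsection{Conclusion of the proof}
For $Q\in\mathcal L$, let $\HD(Q)$ be the set of $\x\in Q$ such that
$\omega^{\PP_Q}(\Delta(\x,r))>\Lambda_1(r/\ell(Q))^{n+1}$ for some $r>0$. By the
weak type $(1,1)$ inequality, $\sigma(\HD(Q))\lesssim\sigma(Q)/\Lambda_1$. By
Lemma \ref{l.LD} we may fix $\Lambda_1$ so that
$R'=R\setminus\bigcup_{Q\in\mathcal L}\HD(Q)$ has
$\sigma(R')\ge\sigma(R)/2$.

Fix $Q\in\mathcal L$ which meets $R'$. Let $\mathcal T$ be the tree of subcubes
of $Q$ not contained in a member of $\LD(Q)$. By the definition of $\LD(Q)$ and
\eqref{e.osc}, $\omega^{\PP_Q}(Q')\gtrsim\sigma(Q')/\sigma(Q)$ for all
$Q'\in\mathcal T$. For $\eps>0$ put
\[
d(\Y)=\eps+\inf\{\|\Y-\x\|+\ell(Q'):\ Q'\in\mathcal T,\ \x\in Q'\cap R'\}.
\]
Let $\y\in\Sigma$ and $2d(\y)\le r\le\ell(Q)$. There are $Q'\in\mathcal T$ and
$\x\in Q'\cap R'$ with $\|\y-\x\|+\ell(Q')<r/2$. Then $\Delta(\y,r)$ is
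contained in $\Delta(\x,2r)$. It also contains the ancestor of $Q'$ whose size
lies in $(r/4,r/2]$, and this ancestor belongs to $\mathcal T$. Hence
$\omega^{\PP_Q}(\Delta(\y,r))\approx(r/\ell(Q))^{n+1}$. So Proposition
\ref{p.main} applies with pole $\PP_Q$ and radius
$\delta(\PP_Q)/4\approx\ell(Q)$.

For $\x\in Q$, let $\rho_Q(\x)=\ell(Q')$ if $\x\in Q'\in\LD(Q)$, and
$\rho_Q(\x)=0$ if $\x\in E_Q$. Then $d\le\eps+2\rho_Q$ on $Q\cap R'$. Cover $Q$
by boundedly many surface balls of radius $\delta(\PP_Q)/4$, recall that
$\beta\le1$, and let $\eps\to0$. We obtain
\[
\int_{Q\cap R'}\int_{\rho_Q(\x)}^{\ell(Q)}\beta(\x,r)^2\,\frac{dr}r\,d\sigma(\x)
\lesssim\sigma(Q).
\]
For each $\x\in R$, the intervals $(\rho_Q(\x),\ell(Q)]$ with
$\x\in Q\in\mathcal L$ cover $(0,\ell(R)]$. Summing over $Q$ and using Lemma
\ref{l.LD}, we verify the hypothesis of Lemma \ref{l.JNS}. This proves Theorem
\ref{t.UR}. \qed

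\section{Proof of Theorem \ref{t.char}: necessity of the connectivity
condition}\label{s.nec}

Assume (a) or (b). Then $\Sigma$ is parabolic uniformly rectifiable by Theorem
\ref{t.UR}, and \eqref{e.K} and Lemma \ref{l.escape} are available. Fix
$\PP\in\Omega$ and put $\PP^-=\PP-(0,\delta(\PP)^2/4)$, so that
$\frac12\delta(\PP)\le\delta(\PP^-)\le\frac32\delta(\PP)$. We shall find
$\lambda$, independent of $\PP$, such that
\begin{equation}\label{e.goal}
\omega^{\PP^-}(F_\lambda(\PP))\ge1/2 .
\end{equation}
By H\"older's inequality and \eqref{e.K}, this gives
$\sigma(F_\lambda(\PP))\gtrsim\delta(\PP)^{n+1}$. Decreasing $\lambda$, we
obtain (c).

\subsection{From monotone paths to carrots}

\begin{lemma}\label{l.upgrade}
Let $\xi:[0,1]\to\ree$ be a continuous path from $\PP^-$ to $\x\in\Sigma$, along
which $t$ does not increase, with $\xi(s)\in\Omega$ for $s<1$. Suppose that
$\diam\xi[s,1]\le A\,\delta(\xi(s))$ for all $s$. Then $\x\in F_\lambda(\PP)$
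for some $\lambda=\lambda(n,A)$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $A$. Let $\rho_k=2^{-k}\diam\xi[0,1]$, and
choose $0=s_0<s_1<\dots$ with $\diam\xi[s_k,1]=\rho_k$. On $[s_k,s_{k+1}]$ we
have $\delta(\xi(s))\ge10\eps\rho_k$, where $\eps=1/(20A)$. Start at $\xi(s_k)$,
and jump repeatedly to the last point of $\xi[s_k,s_{k+1}]$ which is within
distance $\eps\rho_k$ of the current point. All the points visited, except
possibly the last, are $\eps\rho_k$-separated. So $\xi(s_{k+1})$ is reached in at
most $N=N(n,A)$ jumps.

Listing all these points in order, we get $\Y_0=\PP^-,\Y_1,\ldots\to\x$, with
non-increasing times. Let $r_j=\rho_k$ if the jump from $\Y_j$ to $\Y_{j+1}$ is
made in the $k$th piece. Then
\[
\|\Y_j-\Y_{j+1}\|\le\eps r_j,\quad\delta(\Y_j)\ge10\eps r_j,\quad
\|\Y_j-\x\|\le r_j,\quad\sum_{i\ge j}r_i^2\le2Nr_j^2 .
\]
Let $\Y_j'$ be $\Y_j$ moved forward in time by
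$\frac{\eps^2}{2N}\sum_{i\ge j}r_i^2\le\eps^2r_j^2$. Then
$t(\Y_j')-t(\Y_{j+1}')\gtrsim r_j^2$. On the segment from $\Y_{j+1}'$ to $\Y_j'$
we have $\delta\ge8\eps r_j$ and $t-t(\x)\approx r_j^2$, and the spatial
velocity is $O(1/r_j)$. Since $\eps\rho_0\le\delta(\PP)/2$, the point $\Y_0'$
lies on the segment from $\PP^-$ to $\PP$, and we add the segment from $\Y_0'$
to $\PP$. The union of all these segments, parametrized by
$r=(t-t(\x))^{1/2}$, is a $\lambda$-carrot.
\end{proof}

\subsection{Exceptional Whitney regions}
Apply Theorem \ref{t.corona} with $\eta=1/100$. The compact sets
\[
U_Q=\{\Y\in\Omega:\ \ell(Q)/2\le\delta(\Y)\le\ell(Q),\ \dist(\Y,Q)\le2\ell(Q)\}
\]
form a locally finite cover of $\Omega$. Call $Q$ \emph{exceptional} if it is
bad, or if $U_Q$ meets $U_{Q'}$ for some $Q'$ outside the tree of $Q$.

\begin{lemma}\label{l.exc}
The exceptional cubes pack.
\end{lemma}

\begin{proof}
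Call $Q\in\sbf$ \emph{marginal} if
$\dist(Q,\Sigma\setminus Q(\sbf))\le C_2\ell(Q)$, where $C_2$ is large. By ADR,
this includes the cubes with $\ell(Q)\ge\ell(Q(\sbf))/2$. If $\sbf$ has a cube
inside $R$, let $R_\sbf$ be the smaller of $R$ and $Q(\sbf)$. By \eqref{e.thin},
the marginal cubes of $\sbf$ inside $R$ have total measure at most
$C\sigma(R_\sbf)$. At most one tree has $R_\sbf\ne Q(\sbf)$. Since the tops
pack, so do the marginal cubes.

Suppose that $U_Q$ meets $U_{Q'}$, where $Q\in\sbf$ and $Q'\in\sbf'\ne\sbf$. The
sizes of $Q$ and $Q'$ differ by a factor of at most $2$, and
$\dist(Q,Q')\le6\ell(Q')$. We cannot have both $Q\subset Q(\sbf')$ and
$Q'\subset Q(\sbf)$, for then the smaller top would belong to both trees. If
$Q\not\subset Q(\sbf')$, then $Q$ is either disjoint from $Q(\sbf')$ or an
ancestor of it, and in both cases $Q'$ is marginal. The other case is symmetric.
Thus each exceptional cube $Q$ lies within distance $C\ell(Q)$ of a bad or
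marginal cube of comparable size, and the lemma follows.
\end{proof}

Let $Q\in\sbf$ and $\Y\in U_Q$. By \eqref{e.corona},
$|H(\Y)|\ge(1-2\eta)\delta(\Y)>0$. If $H(\Y)>0$, we claim that
\begin{equation}\label{e.lift}
\delta(\Y+ve_0)\ge\tfrac12(\delta(\Y)+v),\qquad0\le v\le5\,\ell(Q(\sbf)).
\end{equation}
Indeed, let $Q'\in\sbf$ be the smallest cube containing $Q$ with
$5\ell(Q')\ge v$. Then $\ell(Q')\le2\delta(\Y)+v$ and
$\dist(\Y+ve_0,Q')\le7\ell(Q')$. By \eqref{e.corona},
$\delta(\Y+ve_0)\ge H(\Y)+v-\eta\,\ell(Q')$, which gives \eqref{e.lift}. If
$H(\Y)<0$, the same estimate holds with $-e_0$ in place of $e_0$.

\subsection{Selecting Brownian paths}
Start $Z$ at $\PP^-$. By Lemma \ref{l.escape} there is $L\ge1$ such that
\begin{equation}\label{e.ev1}
\diam Z[0,\tau]\le L\,\delta(\PP^-)
\end{equation}
with probability at least $3/4$. Let $\mathcal X$ be the family of exceptional
cubes for which $U_Q$ meets $C(\PP^-,2L\delta(\PP^-))$. Let $\tau_Q$ be the first
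time that $Z$ hits $U_Q$. By non-degeneracy, there is $N_1$ such that
$\omega^\Y(\Delta(\x_Q,N_1\ell(Q)))\ge c_0$ for all $\Y\in U_Q$. For
$Q\in\mathcal X$ these surface balls lie in
$\Delta^*=\Delta(\PP^-,N\delta(\PP^-))$, for a fixed large $N$. By the strong
Markov property,
\[
\prob(\tau_Q<\tau)\le c_0^{-1}\,\omega^{\PP^-}\big(\Delta(\x_Q,N_1\ell(Q))\big)
\lesssim\sigma(Q)\inf_Q\M(k^{\PP^-}1_{\Delta^*}).
\]
Lemma \ref{l.exc}, Carleson's embedding lemma and \eqref{e.K} now give
\[
\sum_{Q\in\mathcal X}\prob(\tau_Q<\tau)
\lesssim\int_{\Delta^*}\M(k^{\PP^-}1_{\Delta^*})\,d\sigma\lesssim1 .
\]
Applying Lemma \ref{l.escape} at the times $\tau_Q$, we conclude that
\[
\sum_{Q\in\mathcal X}\prob\big(\tau_Q<\tau,\ \diam Z[\tau_Q,\tau]>A\,\ell(Q)\big)
\lesssim A^{-\alpha}.
\]
Fix $A\ge L$ so that this sum is at most $1/4$. With probability at least $1/2$,
\eqref{e.ev1} holds and none of the events in the sum occurs. To prove
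\eqref{e.goal}, it remains to show that $Z_\tau\in F_\lambda(\PP)$ for every such
path.

\subsection{Lifting the path}
Fix such a path. Let $J\subset[0,\tau]$ consist of $0$, $\tau$, and the times
$s$ at which $Z_s\in U_Q$ for some exceptional $Q$. The set $J$ is closed, and
\begin{equation}\label{e.J}
\diam Z[s,\tau]\le2A\,\delta(Z_s),\qquad s\in J .
\end{equation}
Let $(s_1,s_2)$ be a component of $[0,\tau]\setminus J$. On this interval the
path meets only regions $U_Q$ with $Q$ not exceptional. By connectedness, all
these cubes belong to one tree $\sbf$, and $H(Z_s)$ has constant sign, say
positive. Put $v=\diam Z[s_1,s_2]$. Then $v\le5\ell(Q(\sbf))$. By continuity,
\eqref{e.lift} holds for all $\Y\in Z[s_1,s_2]$.

Replace $Z[s_1,s_2]$ by the following three arcs, parametrized on $[s_1,s_2]$:
the segment from $Z_{s_1}$ to $Z_{s_1}+ve_0$, the translate $Z[s_1,s_2]+ve_0$,
and the segment from $Z_{s_2}+ve_0$ to $Z_{s_2}$. Do this in every component,
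and call the resulting path $\xi$. On each component it differs from $Z$ by at
most $2v$, and $v\to0$ as the length of the component tends to zero. So $\xi$ is
continuous. Time does not increase along $\xi$. By \eqref{e.lift}, $\xi$ avoids
$\Sigma$ until it reaches $Z_\tau$.

If $s\in J$, then $\xi[s,\tau]$ lies within distance $\diam Z[s,\tau]$ of
$Z[s,\tau]$. By \eqref{e.J},
\[
\diam\xi[s,\tau]\le6A\,\delta(\xi(s)),\qquad s\in J .
\]
Now let $s\in(s_1,s_2)$. On the first of the three arcs, \eqref{e.lift} gives
$\delta(\xi(s))\ge\delta(Z_{s_1})/2$, so
$\diam\xi[s,\tau]\le12A\,\delta(\xi(s))$. On the other two, \eqref{e.lift} gives
$\diam\xi[s,s_2]\le4\delta(\xi(s))$. Hence $\delta(Z_{s_2})\le5\delta(\xi(s))$
and $\diam\xi[s,\tau]\le(4+30A)\,\delta(\xi(s))$. Lemma \ref{l.upgrade} applies,
and \eqref{e.goal} follows. \qed

\section{Proof of Theorem \ref{t.char}: sufficiency}\label{s.suff}

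Assume (c), with constant $\lambda$ in Definition \ref{d.john}. Apply Theorem
\ref{t.corona} with $\eta=10^{-4}\lambda^2$.

\subsection{Analysis in a single tree}
Let $\sbf$ be one of the trees of Theorem \ref{t.corona}, or a subtree of one of
them. Put $\ell_0=\ell(Q(\sbf))$, and let $h\ge0$ be bounded and caloric off
$\Sigma$.

Let $\x\in Q\in\sbf$ and $\ell(Q)\le r\le\ell_0$. Apply \eqref{e.corona} to the
ancestor of $Q$ with size in $[r,2r)$, and use the Lipschitz bound for $\psi$.
We find that, whenever $\|\Y-\x\|\le10r/\lambda$,
\begin{equation}\label{e.scale}
\big|\delta(\Y)-|H(\Y)|\big|\le\frac{\lambda r}{100},\qquad
\big|H(\Y)-(Y_0-x_0)\big|\le\frac{\lambda r}{100}.
\end{equation}
This has two consequences. First, if $\gamma$ is a $\lambda$-carrot from $\x$
defined on $[0,\ell_0]$, then $|H(\gamma(r))|\ge\lambda r/2$ for
$\ell(Q)\le r\le\ell_0$, and so $H(\gamma(r))$ has constant sign in that range.
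Second, if $\Y$ and $\Y'$ are within distance $10r/\lambda$ of $\x$, then
\begin{equation}\label{e.seg}
H(\Y),\,H(\Y')\ge\lambda r/4,\quad t(\Y')-t(\Y)\ge r^2/4
\quad\Longrightarrow\quad h(\Y)\lesssim h(\Y').
\end{equation}
Indeed, $\delta\ge\lambda r/5$ on the segment from $\Y$ to $\Y'$, and Harnack's
inequality applies along it. We shall also use the elementary inequality
\begin{equation}\label{e.proj}
\|\Y-\Y'\|\le|H(\Y)|+|H(\Y')|+2\|\pi\Y-\pi\Y'\| .
\end{equation}

\begin{lemma}\label{l.tree}
For each $\theta>0$ there is $A\ge1$, independent of $\sbf$ and $h$, with the
following property. There is a Borel set $B_\sbf$ with
$\sigma(B_\sbf)\le\theta\sigma(Q(\sbf))$ such that
\begin{equation}\label{e.tree}
h\big(\gamma(\ell(Q))\big)\le A\,h(\gamma(\ell_0))
\end{equation}
whenever $Q\in\sbf$, $\x\in Q\setminus B_\sbf$, and $\gamma$ is a
$\lambda$-carrot from $\x$ defined on $[0,\ell_0]$.
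\end{lemma}

\begin{proof}
Let $\rho=2^{-k_0}\ell_0$, where $k_0\ge3$ will depend on $\theta$. We choose $A$
after $k_0$. For $\ell(Q)>\rho$, \eqref{e.tree} follows from \eqref{e.harn} if
$A$ is large. So fix $R\in\sbf$ with $\ell(R)=\rho$, and consider the triples
$(\x,Q,\gamma)$ with $Q\subset R$ for which \eqref{e.tree} fails. By symmetry we
need only treat those with $H(\gamma(\ell(Q)))>0$.

By Vitali's lemma we can select triples $(\x_i,Q_i,\gamma_i)$ such that, with
$r_i=\ell(Q_i)$, the cylinders $C(\x_i,10r_i)$ are disjoint and the cylinders
$C(\x_i,50r_i)$ cover all the points $\x$ in question. It suffices to show that
$\sum r_i^{n+1}\le\theta'\rho^{n+1}$, where $\theta'$ is a small multiple of
$\theta$. Suppose that this fails, and pass to a finite subfamily for which it
still fails.

Put $\A=\x_R+(20\rho e_0,9\rho^2)$. By \eqref{e.scale} with $r=4\rho$,
$H(\A)\ge19\rho$. By \eqref{e.seg} with $r=4\rho$, we have
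$h(\A)\lesssim h(\gamma_i(4\rho))$. Together with \eqref{e.harn} and the failure
of \eqref{e.tree}, this gives
\begin{equation}\label{e.big}
h(\gamma_i(r_i))>c(k_0)\,A\,h(\A)\qquad\text{for all }i .
\end{equation}

Let $D(\z)=\min_i(r_i+\|\z-\pi\x_i\|)$ for $\z\in\re^{n-1}\times\re$. Let
$\widetilde D$ be given by Lemma \ref{l.reg}, and let $\mathcal D$ be the region
above the graph of $\psi+\widetilde D$. This function is regular, with constants
independent of $\theta$ and $k_0$. We claim that
\begin{equation}\label{e.free}
\overline{\mathcal D}\cap\overline{C(\x_R,\ell_0)}\cap\Sigma=\emptyset .
\end{equation}
Let $\y\in\Sigma$ with $\|\y-\x_R\|\le\ell_0$. By \eqref{e.scale}, applied at
$\x_i$ with $r=\max\{r_i,\|\y-\x_i\|/2\}$, we have
$|H(\y)|\le(r_i+\|\y-\x_i\|)/100$. Also $|H(\x_i)|\le r_i/100$. Using
\eqref{e.proj} and minimizing over $i$, we get
$|H(\y)|\le D(\pi\y)/40<\widetilde D(\pi\y)$. This proves \eqref{e.free}.

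By \eqref{e.proj} again, $\|\pi\x_i-\pi\x_j\|\ge4\max\{r_i,r_j\}$ for $i\ne j$.
So the cylinders $C_i'=C'(\pi\x_i,2r_i)$ are disjoint, and $r_i\le D\le3r_i$ on
$C_i'$. Let
\[
G_i=\{\Y\in\partial\mathcal D:\ \pi\Y\in C_i',\ t(\Y)\ge t(\x_i)+2r_i^2\},
\qquad G=\bigcup_iG_i .
\]
Then $|\pi G|\gtrsim\theta'\rho^{n+1}$. On $G_i$ we have $r_i/2\le H\le6r_i$,
and hence $\|\Y-\x_i\|\le11r_i$. By \eqref{e.seg} with $r=r_i$,
$h\gtrsim h(\gamma_i(r_i))$ on $G_i$.

Since $\widetilde D(\pi\A)\le10\rho$, the point $\A$ lies at least $9\rho$ above
$\partial\mathcal D$. Also $G\subset C(\A,40\rho)$, and
$4\rho^2\le t(\A)-t\le10\rho^2$ on $G$. By Theorem \ref{t.LM}, the process $Z$
started at $\A$ exits $\mathcal D$ through $G$ with probability at least
$c(\theta)>0$. When it does so, the exit time is at most $10\rho^2$. Fix $k_0$
so large that $Z$ leaves $C(\x_R,\ell_0)$ within time $10\rho^2$ with
probability at most $c(\theta)/2$. By \eqref{e.free} and optional stopping,
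\[
h(\A)\ge\tfrac12c(\theta)\inf_Gh\gtrsim c(\theta)\min_ih(\gamma_i(r_i)).
\]
For large $A$ this contradicts \eqref{e.big}.
\end{proof}

\subsection{A lower bound for caloric measure}

\begin{proposition}\label{p.BL}
There is $c_0>0$ such that $\omega^\PP(E)\ge c_0$ whenever $\PP\in\Omega$ and
$E\subset F_\lambda(\PP)$ is a Borel set with
$\sigma(E)\ge\frac\lambda2\delta(\PP)^{n+1}$.
\end{proposition}

\begin{proof}
Let $O\supset E$ be relatively open in $\Sigma$, and let
$h(\Y)=\omega^\Y(O)$. By outer regularity it suffices to show that
$h(\PP)\ge c_0$. Choose a power $r_1$ of $2$ in
$(\lambda\delta(\PP)/4,\lambda\delta(\PP)/2]$. Boundedly many cubes of size
$r_1$ meet $E$. Restrict the corona decomposition to their subcubes. The
resulting bad cubes and tops of trees have total measure at most
$C\delta(\PP)^{n+1}$. We may therefore fix $\theta$ so that the sets $B_\sbf$ of
Lemma \ref{l.tree} have total measure less than $\sigma(E)/3$. We may also fix
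$N$ so that the points lying in more than $N$ of these bad cubes and tops form a
set of measure less than $\sigma(E)/3$. Both $\theta$ and $N$ are independent of
$\PP$, $E$ and $O$.

Take $\x\in E$ outside these sets, and a $\lambda$-carrot $\gamma$ from $\x$ to
$\PP$. The cubes of size at most $r_1$ containing $\x$ fall into at most $N$
consecutive runs. Each run is a single bad cube, or lies in one tree and begins
at its top. Use \eqref{e.tree} within the runs, and \eqref{e.harn} between
consecutive runs and from $\gamma(r_1)$ to $\PP$. We obtain
\[
h(\gamma(2^{-k}))\le(CA)^{N+1}h(\PP)\qquad\text{whenever }2^{-k}\le r_1 .
\]
Since $O$ is a neighborhood of $\x$, \eqref{e.hit} shows that
$h(\gamma(2^{-k}))\gtrsim1$ for large $k$.
\end{proof}

\subsection{The weak-$A_\infty$ property}
Put $N_0=2\lambda^{-2}$ and $\Delta_\Y=\Delta(\Y,N_0\delta(\Y))$. Since
$F_\lambda(\Y)\subset\Delta_\Y$, Proposition \ref{p.BL} shows that caloric
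measure is non-degenerate. Let $\eps_0=\min\{\lambda,M^{-1}\}/2$. For Borel sets
$E\subset\Sigma$ and $\Y\in\Omega$, the proposition also gives
\begin{equation}\label{e.BL}
\sigma(E\cap\Delta_\Y)\le\eps_0\,\delta(\Y)^{n+1}
\quad\Longrightarrow\quad\omega^\Y(\Delta_\Y\setminus E)\ge c_0 .
\end{equation}
For a non-empty, bounded, relatively open set $E\subset\Sigma$, define the open
sets
\[
O(E)=\{\Y\in\Omega:\ \sigma(E\cap\Delta_\Y)>\eps_0\,\delta(\Y)^{n+1}\},
\qquad E^*=E\cup\bigcup_{\Y\in O(E)}\Delta_\Y .
\]
Since $E^*\subset E\cup\{\M1_E\ge c\}$, we have $\sigma(E^*)\le C_3\sigma(E)$,
and we may take $C_3\ge2$. Moreover $O(E)$ and $E^*$ lie within distance
$C\sigma(E)^{1/(n+1)}$ of $E$. We claim that
\begin{equation}\label{e.grow}
\omega^\PP(E^*)\ge(1+c_0)\,\omega^\PP(E),\qquad\PP\in\Omega\setminus O(E).
\end{equation}
Indeed, $O(E)$ contains all points of $\Omega$ sufficiently close to a given
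point of $E$. So a path from $\PP$ that ends in $E$ enters $O(E)$ before time
$\tau$. The entrance point $\Y$ belongs to $\Omega\cap\partial O(E)$. Hence it
satisfies the hypothesis of \eqref{e.BL}, and $\Delta_\Y\subset E^*$. By the
strong Markov property, $\omega^\PP(E^*\setminus E)\ge c_0\,\omega^\PP(E)$, which
is \eqref{e.grow}.

Now let $\x\in\Sigma$, $\PP\in\Omega\setminus C(\x,2\rho)$, and let
$E_0\subset\Delta(\x,\rho)$ be non-empty and relatively open. Put
$E_{j+1}=E_j^*$. Suppose that $C_3^J\sigma(E_0)\le\eps_1\rho^{n+1}$, where
$\eps_1$ is a small constant. Summing a geometric series, we see that $E_j$ and
$O(E_j)$ lie in $C(\x,2\rho)$ for all $j\le J$. So \eqref{e.grow} gives
$\omega^\PP(E_0)\le(1+c_0)^{-J}\omega^\PP(\Delta(\x,2\rho))$. Take $J$ as large
as possible, and use outer regularity. We obtain $\kappa\in(0,1)$ such that
\[
\omega^\PP(E)\lesssim\Big(\frac{\sigma(E)}{\rho^{n+1}}\Big)^{\kappa}
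\omega^\PP(\Delta(\x,2\rho))
\qquad\text{for all Borel }E\subset\Delta(\x,\rho);
\]
the estimate is trivial when $\sigma(E)\gtrsim\rho^{n+1}$. In particular
$\omega^\PP\ll\sigma$. Apply the estimate to the set $E$ of points of
$\Delta(\x,\rho)$ where $k^\PP>s\fint_{\Delta(\x,2\rho)}k^\PP\,d\sigma$. This
gives $\sigma(E)\lesssim s^{-1/(1-\kappa)}\rho^{n+1}$, and therefore
\eqref{e.RH} holds for every $q<1/(1-\kappa)$.

Thus (c) implies (b). We proved in Section \ref{s.cal} that (b) implies (a), and
in Section \ref{s.nec} that (a) implies (c). The last assertion of Theorem
\ref{t.char} is contained in Lemma \ref{l.pot}. The proof is complete. \qed

\end{document}
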